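\documentclass[a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Examples}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dx}{\,\mathrm{d}}
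\renewcommand{\P}{\mathbb{P}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\vol}{vol}

\title{Poisson statistics for the distinct Laplace eigenvalues\\ of products of square flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the distinct Laplace eigenvalues of a product of $r$ square flat tori. If $r\geq 3$ we prove that, for almost every choice of the side lengths, their local statistics converge to those of a Poisson point process. All the correlation functions converge, and the spacing distribution tends to the exponential law. If $r=2$, the Poisson limit holds outside a set of energies of logarithmic density zero, and this set cannot be removed. This proves the Berry--Tabor Conjecture, in the form used by random models of point scatterers, for a family of rectangular flat tori. The proof is unconditional: a sieve takes the place of the conjectures of Hardy--Littlewood type.
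\end{abstract}

\begin{description}
\item{\textbf{Keywords:}} Berry--Tabor Conjecture, Flat torus, Poisson point process, Quantum chaos, Sums of two squares.
\item{\textbf{Mathematics Subject Classification 2020:}} 11E25, 11N36, 58J50, 60G55, 81Q50.
\end{description}

\tableofcontents

\section{Introduction}

\subsection{Background}

A free particle on a closed Riemannian manifold is described classically by the geodesic flow, and quantum mechanically by the Laplacian $\Delta$. A basic problem of quantum chaos is to understand how the dynamics of the flow shows in the large eigenvalues of $\Delta$. For an integrable flow, Berry and Tabor~\cite{BT} conjectured that these eigenvalues generically look like a Poisson point process at the scale of their mean spacing. In particular, the spacings should be exponentially distributed. Flat tori and rectangular boxes are the standard test cases.

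This conjecture underlies the predictions for \v{S}eba's point scatterers~\cite{Seb}, both for their spectra~\cite{BGS} and for their eigenfunctions~\cite{KMWi}. In~\cite{LU}, Letendre and Uebersch\"ar find the limit distribution of the moments of the new eigenfunctions, in a model where the \emph{distinct} Laplace eigenvalues of a rectangular flat torus are replaced by a Poisson process. The multiplicities are recorded separately, and may grow with the energy as they do on the square torus. It is natural to ask whether the distinct eigenvalues of some actual flat torus behave in this way.

The known results on flat tori concern correlations of bounded order. In dimension $2$, the pair correlation is Poissonian for almost every torus by Sarnak~\cite{Sar}, and under a Diophantine condition by Eskin, Margulis and Mozes~\cite{EMM}; see also~\cite{LMW}. Kim, Marklof and Welsh~\cite{KMWe} treated the pair correlation of Diophantine boxes in dimension $3$. Aistleitner, Blomer and Radziwi\l\l~\cite{ABR} computed the triple correlation on average over $2$-dimensional tori. VanderKam~\cite{Van} obtained the $k$-point correlation for almost every torus of dimension at least $2k$. No finite set of correlations determines the spacing distribution.

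On the square torus, the distinct eigenvalues are proportional to the sums of two squares. Following Connors and Keating~\cite{CK}, Freiberg, Kurlberg and Rosenzweig~\cite{FKR} showed that they have Poisson statistics, assuming an analogue of the Hardy--Littlewood $k$-tuples conjecture. This is the counterpart of Gallagher's theorem~\cite{Gal} on primes; see also~\cite{Hei} for other binary forms. Unconditional Poisson laws are known in related problems: for lattice points near random curves~\cite{Sin,Maj}, for $\alpha n^2$ modulo $1$ along subsequences~\cite{RSZ}, and for the angles of lattice points on circles~\cite{KL}. To our knowledge, there was no flat torus, in any dimension, whose spacing distribution was known to converge to the exponential law, with or without multiplicities. The present paper provides such tori.

\subsection{Setting and main results}
\label{subsec results}

Let $r\geq 2$ and $\beta=(\beta_1,\dots,\beta_r)\in(0,+\infty)^r$. We consider the $2r$-dimensional rectangular flat torus
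\[
\T_\beta=\prod_{i=1}^r \R^2\big/\big(2\pi\beta_i^{-1/2}\,\Z^2\big).
\]
Its Laplacian describes $r$ free particles, with masses proportional to $\beta_1^{-1},\dots,\beta_r^{-1}$, on a fixed square torus. Let $S=\{m^2+n^2\mid m,n\in\Z\}$. The eigenvalues are the numbers $\beta\cdot n=\beta_1n_1+\dots+\beta_rn_r$ with $n\in S^r$. We denote by $\lambda_0<\lambda_1<\cdots$ the distinct eigenvalues.

By Landau's Theorem, $S$ has about $b_0x(\ln x)^{-1/2}$ elements up to $x$, where $b_0=0.764\dots$ Hence, if the $\beta_i$ are linearly independent over $\Q$, the number of $\lambda_j\leq\lambda$ is asymptotic to
\begin{equation}
\label{eq W}
\cW(\lambda)=\frac{c}{r!\,\beta_1\cdots\beta_r}\,\frac{\lambda^r}{(\ln\lambda)^\kappa},
\end{equation}
with $c=b_0^r$ and $\kappa=\frac r2$. We modify $\cW$ on a bounded interval so that it is an increasing diffeomorphism of $[0,+\infty)$.

\begin{dfn}
\label{def Xi}
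The \emph{unfolded levels} are the numbers $x_j=\cW(\lambda_j)$. For $E>0$, we denote by $\Xi_E$ the point process $\{x_j-t\mid j\geq0\}$ on $\R$, where $t$ is uniform in $[0,\cW(E)]$. We denote by $\Pi$ the Poisson point process of intensity $1$ on $\R$.
\end{dfn}

The only source of randomness in $\Xi_E$ is $t$. The torus is fixed.

\begin{thm}
\label{thm main}
Let $r\geq3$. For Lebesgue almost every $\beta$, we have $\Xi_E\to\Pi$ in distribution as $E\to+\infty$. Moreover, for every bounded interval $V$, all the moments of $\Xi_E(V)$ converge to those of $\Pi(V)$.
\end{thm}

\begin{cor}
\label{cor spacings}
Let $r\geq3$. For almost every $\beta$ and every $s\geq0$,
\[
\frac1J\card\{j\leq J\mid x_{j+1}-x_j>s\}\xrightarrow[J\to+\infty]{}e^{-s}.
\]
Moreover, for every $k\geq2$ and every continuous compactly supported $h:\R^{k-1}\to\R$,
\[
\frac1J\sum_{\substack{j_1,\dots,j_k\text{ distinct}\\ j_1\leq J}}h(x_{j_2}-x_{j_1},\dots,x_{j_k}-x_{j_1})\xrightarrow[J\to+\infty]{}\int_{\R^{k-1}}h.
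\]
\end{cor}

The condition $r\geq3$ is sharp.

\begin{thm}
\label{thm two}
Let $r=2$. For almost every $\beta$, the following holds.
\begin{enumerate}
\item We have $\Xi_E\to\Pi$ in distribution as $E\to+\infty$ outside a set of logarithmic density zero.
\item There is a sequence $E\to+\infty$ along which $\Xi_E$ does not converge to $\Pi$.
\end{enumerate}
\end{thm}

We only use two properties of the set $S$.

\begin{dfn}
\label{def regular}
A set $A$ of non-negative integers is \emph{regular}, with constant $c_A>0$ and exponent $\kappa_A\in[0,1]$, if it satisfies the following conditions.
\begin{itemize}
\item[(R1)] For every $C>0$, we have $\card(A\cap J)\sim c_A|J|(\ln X)^{-\kappa_A}$ as $X\to+\infty$, uniformly over the intervals $J\subset[0,X]$ of length $|J|\geq X(\ln X)^{-C}$.
\item[(R2)] There is a set of primes $\mathcal P_A$ such that $\sum_{p\in\mathcal P_A,\,p\leq x}\frac1p=\kappa_A\ln\ln x+O(1)$, and such that if $p\in\mathcal P_A$ divides $n\in A$, then $n=p$ or $p^2$ divides $n$.
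\end{itemize}
\end{dfn}

\begin{ex}
\label{ex regular}
\begin{enumerate}
\item The set $S$ is regular, with constant $b_0$ and exponent $\frac12$. In (R2) we take the primes congruent to $3$ modulo $4$. For (R1), recall that for every $m\geq 0$ the counting function of $S$ equals
\[
\frac{x}{\sqrt{\ln x}}\left(b_0+\frac{b_1}{\ln x}+\dots+\frac{b_m}{(\ln x)^m}+O\left(\frac{1}{(\ln x)^{m+1}}\right)\right),
\]
by the Landau--Selberg--Delange method~\cite[Chap.~II.5]{Ten}. It suffices to take $m>C$ and to subtract the expansions at the endpoints of $J$.
\item The set $\{m^2+n^2\mid m,n\geq1\}$ differs from $S$ by a set of squares, so it is regular. It corresponds to a square billiard with Dirichlet boundary conditions.
\item The sums of three squares and the non-negative integers are regular with exponent $0$. The primes are regular with exponent $1$.
\end{enumerate}
\end{ex}

Given regular sets $A_1,\dots,A_r$, we set $c=\prod_i c_{A_i}$ and $\kappa=\sum_i\kappa_{A_i}$, and we let $(\lambda_j)$ be the distinct values of $\beta\cdot n$ for $n\in A_1\times\dots\times A_r$. We define $\cW$ by Eq.~\eqref{eq W} and $\Xi_E$ by Def.~\ref{def Xi}.

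\begin{thm}
\label{thm general}
Let $r\geq2$ and let $A_1,\dots,A_r$ be regular sets.
\begin{enumerate}
\item If $\kappa>1$, the conclusions of Thm.~\ref{thm main} and Cor.~\ref{cor spacings} hold for almost every $\beta$.
\item If $\kappa>0$ then, for almost every $\beta$, we have $\Xi_E\to\Pi$ in distribution as $E\to+\infty$ outside a set of logarithmic density zero.
\end{enumerate}
\end{thm}

Thus Thm.~\ref{thm main} also holds for $r\geq 3$ particles in a square box with Dirichlet conditions. It remains true if we multiply $\T_\beta$ by cubic tori of dimension at least $3$ and of generic sizes. Let us describe the three steps of the proof.

\paragraph{Step 1: the candidates.} At energies of order $X$, consider a window containing $O(1)$ levels on average. It contains about $K=(\ln X)^\kappa$ numbers $\beta\cdot n$ with $n\in\Z^r$, which we call candidates. The corresponding vectors $n$ form a generalized arithmetic progression. Its steps are large and vary with $\beta$, while its coefficients are bounded by a power of $\ln X$. The levels are obtained by thinning the candidates, and we have to show that this thinning behaves as if it were independent.

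\paragraph{Step 2: the sieve majorant.} Let $\Phi_\beta(n)$ count the $k$-tuples of levels close to $\beta\cdot n$, leaving out $n$ itself. We want to show that $\Phi_\beta$ has the same mean on $S^r$ as on $\Z^r$. If this fails for too many $\beta$, we average $\Phi_\beta$ over these parameters and obtain a function $F$ which is abnormal on $S^r$. Now $S^r$ is essentially contained in a sifted set which is only slightly larger. Thanks to Step~1, the variance of $F$ on this sifted set is the same as on $\Z^r$.

\paragraph{Step 3: a variance bound.} On $\Z^r$ the function $\Phi_\beta$ essentially depends on $\beta\cdot n$ alone. An average of such functions over enough directions $\beta$ has a small variance. This gives a contradiction, and the factorial moments are then computed by induction on $k$.

\subsection{Discussion of the results}

Our results do not settle the Berry--Tabor Conjecture in dimension $2$, which is the setting of~\cite{LU}. For the square torus there is no parameter to average over. For an irrational rectangle the relevant set is that of the squares, so that $K$ is a power of $X$ and Step~2 breaks down. We also stress that the eigenvalues of $\T_\beta$ have unbounded multiplicities, and that we count each of them once, as in~\cite{CK,FKR,LU}. Finally, we exhibit no explicit admissible~$\beta$.

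The sparseness of $S$ is the source of the Poisson law. The values of a linear form at all integer points have other statistics, governed by random lattices; see Marklof~\cite{Mar}. The obstruction in Thm.~\ref{thm two} comes from good rational approximations, as in Walker's work~\cite{Wal} on the multiples $\alpha p$ along primes. The closest use of thinning that we know of is due to Hauke~\cite{Hau}, who obtains Poisson spacings for the multiples of a badly approximable number along rough integers. In that case the correlations of the thinning set are given by the sieve itself. Those of $S$ are unknown, and we never evaluate them.

Step~2 uses the pseudorandom majorants and the generalized von Neumann inequality of Green and Tao~\cite{GT}. Removing the majorant in front of the square of a dual function is the densification idea of Conlon, Fox and Zhao~\cite{CFZ}. The estimate in Step~3 is a discrete form of Kaufman's argument~\cite{Kau} on projections. Linear correlations of $S$ with fixed coefficients can be computed by higher order Fourier analysis, see Matthiesen~\cite{Matt}. Here the coefficients are unbounded, and averaging over them spares us any inverse theorem.

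\subsection{Organization of the paper}

Sect.~\ref{sec candidates} describes the candidates and proves the variance bound. Sect.~\ref{sec majorant} introduces the majorant and shows how to remove it. The theorems are proved in Sect.~\ref{sec proofs}, the key estimate being Prop.~\ref{prop key}. The classical results we rely on are stated in App.~\ref{app reminder}, and a technical lemma is proved in App.~\ref{app technical}.

\section{The candidate levels}
\label{sec candidates}

This section is purely geometric. We fix our notations in Sect.~\ref{subsec notations}, study the integer vectors that are almost orthogonal to $\beta$ in Sect.~\ref{subsec bases}, and prove the variance bound in Sect.~\ref{subsec variance}.

\subsection{Notations}
\label{subsec notations}

We fix regular sets $A_1,\dots,A_r$ with $r\geq2$ and $\kappa>0$. We also fix $a>1$ and a finite union $U$ of bounded intervals. The parameter $\beta$ ranges over $\cC=[a^{-1},a]^r$, and $|\cdot|$ denotes the Lebesgue measure of a set. The scale $X$ is a power of $2$ going to infinity. We set
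\[
\ell=\ln X,\qquad K=\ell^\kappa,\qquad \delta=KX^{1-r},\qquad \cB=\{1,\dots,X\}^r.
\]
We will often use that $X/\delta=X^r/K$. Implied constants may depend on the fixed data and on the fixed parameters $k$, $m$, $M$, $C$ below, but never on $X$ or $\beta$. We write $(x)_k=x(x-1)\cdots(x-k+1)$, with $(x)_0=1$.

Functions on $\cB$ are extended by $0$ to $\Z^r$, and $\|g\|$ is the $\ell^2$ norm. For $g:\cB\to\R$ and $\tau\in\R$, let
\[
I_\beta(n,\tau)=\one_U\left(\frac{\beta\cdot n-\tau}{\delta}\right)\qquad\text{and}\qquad Z_\beta[g](\tau)=\sum_{n\in\cB}g(n)I_\beta(n,\tau).
\]
Let $L$ be the power of $2$ lying in $[K^2,2K^2)$. We cut $\cB$ into $L^r$ cubes of side $X/L$, called \emph{cells}. We denote by $\overline g$ the function which is equal, on each cell, to the mean of $g$ on this cell.

\subsection{Bases of almost orthogonal vectors}
\label{subsec bases}

Two points of $\cB$ lying in the same window differ by a vector in a bounded dilate of
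\[
D_\beta=\left\{w\in\R^r \;\middle|\; |w|_\infty\leq X,\ |\beta\cdot w|\leq\delta\right\}.
\]
This is a symmetric convex body, and $\vol D_\beta\asymp K$.

\begin{dfn}
\label{def good}
We say that $\beta\in\cC$ is \emph{good} at scale $X$ if:
\begin{itemize}
\item[(G1)] the lattice $\Z^r$ has a basis contained in $(\ln\ell)^{-1}D_\beta$;
\item[(G2)] no non-zero vector of $\Z^r\cap\ell D_\beta$ has a vanishing coordinate.
\end{itemize}
We denote by $\cG$ the set of good parameters. For $\beta\in\cG$, we let $v_1,\dots,v_r$ be the first basis satisfying (G1), in some fixed enumeration of the bases of $\Z^r$.
\end{dfn}

\begin{lem}
\label{lem good}
We have $|\cC\setminus\cG|\ll(\ln\ell)^rK^{-1}$.
\end{lem}

\begin{proof}
Suppose that (G1) fails. By Thm.~\ref{thm Mahler}, there is a non-zero $q\in\Z^r\cap RD_\beta^*$, where $D_\beta^*$ is the polar body and $R$ is a constant multiple of $\ln\ell$. The polar body is the convex hull of $\pm\beta/\delta$ and of the $\ell^1$ ball of radius $1/X$. Hence $q=t\beta+e$, with $|t|\leq R/\delta$ and $|e|\leq R/X$. It follows that $|q|\ll R/\delta$ and that $\beta$ lies within $O(R/(X|q|))$ of the line $\R q$. The measure of these parameters is
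\[
\ll\sum_{0<|q|\ll R/\delta}\left(\frac{R}{X|q|}\right)^{r-1}\ll\frac{R^r}{X^{r-1}\delta}=\frac{R^r}{K}.
\]
For $w\neq0$, the set of $\beta\in\cC$ such that $|\beta\cdot w|\leq\ell\delta$ has measure $O(\ell\delta/|w|)$. Summing over the integer vectors with $|w|_\infty\leq\ell X$ and a vanishing coordinate, we see that (G2) fails on a set of measure $O(\ell^rK/X)$.
\end{proof}

\begin{lem}
\label{lem counting}
Let $\beta\in\cG$ and let $C\geq1$ be fixed.
\begin{enumerate}
\item If $V$ is convex and contained in a translate of $CD_\beta$, then $\card(V\cap\Z^r)=\vol V+O(K/\ln\ell)$.
\item Every $w\in\Z^r\cap CD_\beta$ can be written as $w=\sum_l j_lv_l$, with integers $j_l=O(K)$.
\end{enumerate}
\end{lem}

\begin{proof}
After a linear change of variables, $D_\beta$ lies between two concentric balls of radii $\asymp1$. The lattice then has covolume $\asymp K^{-1}$ and, by (G1), a fundamental domain of diameter $O(1/\ln\ell)$. The $\eta$-neighborhood of the boundary of a convex set of bounded diameter has volume $O(\eta)$, which proves the first point. For the second one, Cramer's rule expresses $\pm j_l$ as the determinant of $r$ vectors of $CD_\beta$. Such a determinant is $O(\vol D_\beta)$.
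\end{proof}

We will use the following consequences, for $\beta\in\cG$. First, $Z_\beta[1](\tau)\ll K$ for all $\tau$. Second, uniformly for $x=\tau/X$ in a compact subset of $(0,\min_i\beta_i)$,
\begin{equation}
\label{eq candidates}
\frac cK\,Z_\beta[1](\tau)=|U|\,\mu(x)+o(1),\qquad\text{where}\quad\mu(x)=\frac{c\,x^{r-1}}{(r-1)!\,\beta_1\cdots\beta_r}.
\end{equation}

For $\beta\in\cG$ and $1\leq i\leq r$, let $y^i(\beta)\in\Z^r\cap[-X,X]^r$ be the list of the $i$-th coordinates of $v_1,\dots,v_r$. The next lemma says that this vector is spread out as $\beta$ varies.

\begin{lem}
\label{lem rows}
For every $i$ and every $y\in\Z^r$, we have $|\{\beta\in\cG\mid y^i(\beta)=y\}|\ll(K/X)^r$.
\end{lem}

\begin{proof}
By symmetry we may assume that $i=1$. Let $\gamma=(\beta_1,\dots,\beta_{r-1})/\beta_r$, which ranges over a bounded set. It is enough to bound the measure of the corresponding set of $\gamma$.

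Write the matrix with rows $v_1,\dots,v_r$ as $(W\,|\,b)$, where $b$ is its last column. The first column of $W$ is $y$, so there are $O(X^{r(r-2)})$ possibilities for $W$. Let us fix one of them. Since $v_l\in D_\beta$, we have
\begin{equation}
\label{eq W gamma}
|W\gamma+b|_\infty\leq a\delta.
\end{equation}
Let $\omega\in\Z^r$ be the vector of signed maximal minors of $W$, so that $\omega\cdot b=\det(W\,|\,b)=\pm1$ and $\omega$ is orthogonal to the columns of $W$. Taking the inner product of $W\gamma+b$ with $\omega$, we get $1\leq ra\delta|\omega|_\infty$.

Given $b$, the set of $\gamma$ satisfying Eq.~\eqref{eq W gamma} has measure at most $(2a\delta)^{r-1}/|\omega|_\infty\ll\delta^r$, as one sees by keeping the $r-1$ rows of $W$ that form the largest minor. The vectors $b$ that complete $W$ into a unimodular matrix form two classes modulo $W\Z^{r-1}$. Changing $b$ within its class translates the set of $\gamma$ by an integer vector. Hence, given $W$, the admissible $\gamma$ in a bounded set have measure $O(\delta^r)$. Finally, $X^{r(r-2)}\delta^r=(K/X)^r$.
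\end{proof}

\subsection{The variance bound}
\label{subsec variance}

\begin{lem}
\label{lem variance}
If $u:\cB\to\R$ satisfies $\overline u=0$, then
\[
\int_\cC\int_\R Z_\beta[u](\tau)^2\dx\tau\dx\beta\ll\delta\,\|u\|^2.
\]
\end{lem}

\begin{proof}
Let $\widehat u(\theta)=\sum_nu(n)e^{-2i\pi\theta\cdot n}$. The Fourier transform of $\one_U$ at $t$ is $O((1+|t|)^{-1})$. By Plancherel's Theorem, the inner integral is $\ll\delta^2\int_\R|\widehat u(t\beta)|^2(1+\delta|t|)^{-2}\dx t$. We set $\theta=t\beta$ for fixed $t$, and then integrate over $|t|\asymp|\theta|$. The left-hand side is therefore
\[
\ll\delta^2\int_{\R^r}\frac{|\widehat u(\theta)|^2}{|\theta|^{r-1}(1+\delta|\theta|)^2}\dx\theta.
\]
We show that the last integral is $O(\|u\|^2/\delta)$.

By periodicity and Parseval's Identity, the unit cubes centered at the points $q\in\Z^r\setminus\{0\}$ contribute
\[
\ll\|u\|^2\sum_{q\neq0}|q|^{1-r}(1+\delta|q|)^{-2}\ll\|u\|^2/\delta.
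\]
In the central cube, the region $|\theta|\geq K/X$ contributes at most $(X/K)^{r-1}\|u\|^2\leq\|u\|^2/\delta$.

If $|\theta|<K/X$, the function $n\mapsto e^{-2i\pi\theta\cdot n}$ varies by $O(K/L)$ on each cell. Since $\overline u=0$, we get $|\widehat u(\theta)|\ll(K/L)X^{r/2}\|u\|$. This region contributes $\ll K^3L^{-2}X^{r-1}\|u\|^2\leq\|u\|^2/\delta$, because $L\geq K^2$.
\end{proof}

\section{The sieve majorant}
\label{sec majorant}

In Sect.~\ref{subsec def majorant} we embed the sets $A_i$ in sifted sets, and deduce a first bound on the moments of the number of levels in a window. In Sect.~\ref{subsec removal} we show that the sifted sets do not correlate with the functions counting nearby levels.

\subsection{Definition and first estimates}
\label{subsec def majorant}

Let $z_0=\exp((\ln\ell)^2)$ and $z_1=X^{1/(\ln\ell)^2}$. Note that $z_0$ exceeds every fixed power of $\ell$. For $1\leq i\leq r$, let $R_i$ be the set of integers having no prime factor in $\mathcal P_{A_i}\cap(z_0,z_1]$. We set
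\[
\sigma_i=\prod_{p\in\mathcal P_{A_i}\cap(z_0,z_1]}\left(1-\frac1p\right),\qquad\nu_i=\sigma_i^{-1}\one_{R_i},\qquad f_i=\one_{A_i\cap R_i\cap[1,X]}.
\]
We also set $\sigma=\prod_i\sigma_i$ and, for $n\in\Z^r$, $\nu(n)=\prod_i\nu_i(n_i)$ and $f(n)=\prod_if_i(n_i)$. By (R2), we have $\sigma_i\asymp(\ln z_0/\ln z_1)^{\kappa_{A_i}}$. Hence $\nu_i\ll\ell$, and
\begin{equation}
\label{eq majorant}
0\leq f\leq\sigma\nu,\qquad K\sigma\asymp(\ln\ell)^{4\kappa}=\ell^{o(1)}.
\end{equation}
By (R2) again, the number of elements of $A_i\cap[0,X]$ at which $f_i$ vanishes is at most
\begin{equation}
\label{eq discarded}
1+z_1+\sum_{p>z_0}\frac X{p^2}\ll\frac X{z_0}.
\end{equation}
Together with (R1), this gives
\begin{equation}
\label{eq f bar}
\overline f=\frac{c+o(1)}K\qquad\text{uniformly on }\cB.
\end{equation}

\begin{lem}
\label{lem sieve}
Let $m\geq1$ and $C>0$ be fixed. For any distinct integers $h_1,\dots,h_m\in[-X^2,X^2]$ and any interval $J$ of at most $X$ integers,
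\[
\sum_{n\in J}\prod_{t=1}^m\nu_i(n+h_t)=\card J+O(X\ell^{-C}).
\]
\end{lem}

\begin{proof}
We apply Thm.~\ref{thm fundamental} with $z=z_1$ and $s=\frac12(\ln\ell)^2$, so that $z^s=X^{1/2}$. For each $p\in\mathcal P_{A_i}\cap(z_0,z_1]$ we remove the classes $-h_1,\dots,-h_m$ modulo $p$. These $m$ classes are distinct, except for the $O(\ell)$ primes that divide one of the differences $h_t-h_{t'}$. Hence the product of the local densities is $\sigma_i^m(1+O(\ell/z_0))$. Both $\ell/z_0$ and $e^{-s}$ are $O(\ell^{-C})$.
\end{proof}

From now on we write $\cN_\beta=Z_\beta[f]$. Up to the few vectors discarded in Eq.~\eqref{eq discarded}, $\cN_\beta(\tau)$ counts the levels in $\tau+\delta U$ that come from $\cB$.

\begin{lem}
\label{lem crude moments}
For fixed $m\geq1$ and uniformly in $\beta\in\cG$, we have $\int_\R\cN_\beta(\tau)^m\dx\tau\leq X\ell^{o(1)}$.
\end{lem}

\begin{proof}
It is enough to bound the factorial moments. For a suitable constant $C$,
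\[
\int_\R(\cN_\beta)_m\dx\tau\ll\delta\sum_{w_1,\dots,w_m}\ \sum_{n\in\cB}\ \prod_{t=1}^mf(n+w_t),
\]
where the $w_t\in\Z^r\cap CD_\beta$ are distinct and $w_1=0$. There are $O(K^{m-1})$ such tuples by Lem.~\ref{lem counting}. By (G2), for each $i$, the $i$-th coordinates of the $w_t$ are distinct. By Eq.~\eqref{eq majorant} and Lem.~\ref{lem sieve}, the sum over $n$ is then $O(\sigma^mX^r)$. The total is $O(X(K\sigma)^m)$.
\end{proof}

\subsection{Removal of the majorant}
\label{subsec removal}

\begin{dfn}
\label{def Phi}
Let $k\geq0$ be fixed. For $n\in\cB$, we set
\[
\Phi_\beta(n)=\frac1\delta\int_\R I_\beta(n,\tau)\,\big(\cN_\beta(\tau)-f(n)\big)_k\dx\tau.
\]
\end{dfn}

When $I_\beta(n,\tau)=1$, the integer $\cN_\beta(\tau)-f(n)$ counts the points other than $n$ that contribute to $\cN_\beta(\tau)$. Expanding the falling factorial, we obtain
\begin{equation}
\label{eq Phi expanded}
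\Phi_\beta(n)=\sum_{w_1,\dots,w_k}\psi_\beta(w_1,\dots,w_k)\prod_{t=1}^kf(n+w_t).
\end{equation}
Here the $w_t$ are distinct \emph{non-zero} integer vectors in a bounded dilate of $D_\beta$, and the weight
\[
\psi_\beta(w_1,\dots,w_k)=\int_U\prod_{t=1}^k\one_U\left(v+\frac{\beta\cdot w_t}\delta\right)\dx v\in[0,|U|]
\]
does not depend on $n$. In particular, $0\leq\Phi_\beta\ll K^k$ for $\beta\in\cG$.

The following lemma is proved in App.~\ref{app technical}.

\begin{lem}
\label{lem decoupling}
Let $m\geq0$, $M\geq1$ and $C,C'>0$ be fixed. Let $J\subset[1,X]$ be an interval of integers, and let $j_1,\dots,j_m\in\Z^M$ be non-zero vectors with $|j_t|_\infty\leq\ell^{C'}$. Then
\[
\sum_{y\in\Z^M\cap[-X,X]^M}\left|\sum_{n\in J}(\nu_i(n)-1)\prod_{t=1}^mf_i(n+j_t\cdot y)\right|\ll X^{M+1}\ell^{-C}.
\]
\end{lem}

\begin{prop}
\label{prop removal}
Let $C>0$ be fixed. For every cell $Q$ and all $e,e'\in\{0,1\}$,
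\[
\int_\cG\int_\cG\left|\sum_{n\in Q}(\nu(n)-1)\,\Phi_\beta(n)^e\,\Phi_{\beta'}(n)^{e'}\right|\dx\beta\dx\beta'\ll X^r\ell^{-C}.
\]
\end{prop}

\begin{proof}
We treat the case $e=e'=1$. The other cases are the same with fewer factors.

Expand $\Phi_\beta$ and $\Phi_{\beta'}$ by Eq.~\eqref{eq Phi expanded}, and write the vectors $w_t$ and $w'_t$ in the bases attached to $\beta$ and $\beta'$. By Lem.~\ref{lem counting}, their coordinate vectors $j_t,j'_t\in\Z^r$ are non-zero and of size $O(K)$. There are $\ell^{O(1)}$ choices for them, so we may fix one choice and bound the weights $\psi$ by $|U|$. The $i$-th coordinate of $w_t$ is $j_t\cdot y^i(\beta)$, and that of $w'_t$ is $j'_t\cdot y^i(\beta')$.

Write $Q=J_1\times\dots\times J_r$ and
\[
\nu(n)-1=\sum_{i=1}^r(\nu_i(n_i)-1)\prod_{i'<i}\nu_{i'}(n_{i'}).
\]
For each $i$, the sum over $n\in Q$ is a product of $r$ one-dimensional sums. We bound those of index different from $i$ by $O(X\ell)$. The remaining one is $H(y^i(\beta),y^i(\beta'))$, where
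\[
H(y,y')=\sum_{n\in J_i}(\nu_i(n)-1)\prod_{t=1}^kf_i(n+j_t\cdot y)\,f_i(n+j'_t\cdot y').
\]
By Lem.~\ref{lem rows}, the integral of its modulus over $\cG\times\cG$ is
\[
\ll\left(\frac KX\right)^{2r}\sum_{y,y'\in\Z^r\cap[-X,X]^r}|H(y,y')|.
\]
We apply Lem.~\ref{lem decoupling} with $M=2r$ and the non-zero vectors $(j_t,0)$ and $(0,j'_t)$. The last expression is $O(X\ell^{-C''})$ for every fixed $C''$, which absorbs all the losses of the form $\ell^{O(1)}$.
\end{proof}

\section{Proof of the main results}
\label{sec proofs}

We prove the key estimate in Sect.~\ref{subsec key} and deduce the factorial moments in Sect.~\ref{subsec moments}. Sect.~\ref{subsec conclusion} contains the proof of Thm.~\ref{thm general}. By Examples~\ref{ex regular}, this implies Thm.~\ref{thm main}, Cor.~\ref{cor spacings} and the first point of Thm.~\ref{thm two}. The second point of Thm.~\ref{thm two} is proved in Sect.~\ref{subsec two}.

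\subsection{The key estimate}
\label{subsec key}

A \emph{dyadic cube} is a product $\Omega\subset(0,1]^r$ of intervals of the form $(2^{-m}l,2^{-m}(l+1)]$. If $\Omega$ is fixed and $X$ is large, then $\cB\cap X\Omega$ is a union of cells.

\begin{prop}
\label{prop key}
Let $k\geq0$, a dyadic cube $\Omega$ and $\epsilon>0$ be fixed. For $X$ large enough, the set $\cE$ of parameters $\beta\in\cG$ such that
\begin{equation}
\label{eq key}
\left|\sum_{n\in\cB\cap X\Omega}\big(f(n)-\overline f(n)\big)\Phi_\beta(n)\right|>\ell^{-\epsilon/4}\,\frac{X^r}K
\end{equation}
has measure at most $\ell^\epsilon/K$.
\end{prop}

\begin{proof}
If $k=0$ then $\Phi_\beta$ is constant and $\cE$ is empty. Let $k\geq1$ and assume that $|\cE|>\ell^\epsilon/K$. Let $s(\beta)=\pm1$ be the sign of the sum in Eq.~\eqref{eq key}. We define two functions on $\cB$ by
\[
F=\frac1{|\cE|}\int_\cE s(\beta)\Phi_\beta\dx\beta\qquad\text{and}\qquad u=(F-\overline F)\one_{X\Omega}.
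\]
Note that $\overline u=0$ and $|F|\ll K^k$. We give incompatible lower and upper bounds for $\|u\|^2$.

\emph{Lower bound.} Averaging Eq.~\eqref{eq key} over $\cE$, we get
\[
\ell^{-\epsilon/4}\frac{X^r}K\leq\sum_{n\in\cB\cap X\Omega}(f-\overline f)F=\sum_{n\in\cB}fu\leq\left(\sum_{n\in\cB}f\right)^{1/2}\left(\sigma\sum_{n\in\cB}\nu u^2\right)^{1/2}.
\]
By Eq.~\eqref{eq majorant} and~\eqref{eq f bar}, this yields $\sum\nu u^2\geq X^r\ell^{-\epsilon/2-o(1)}$.

On a cell $Q\subset X\Omega$ we have $u^2=F^2-2c_QF+c_Q^2$, where $c_Q=O(K^k)$ is a constant. We insert the definition of $F$ and apply Prop.~\ref{prop removal} to each of the three terms. The number of cells, the constants $c_Q$ and $|\cE|^{-1}$ are all bounded by $\ell^{O(1)}$. Hence $\sum(\nu-1)u^2=O(X^r\ell^{-C})$ for every fixed $C$, and
\begin{equation}
\label{eq lower}
\|u\|^2\geq X^r\ell^{-\epsilon/2-o(1)}.
\end{equation}

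\emph{Upper bound.} For $n\in\cB$, let
\[
\Phi^\circ_\beta(n)=\frac1\delta\int_\R I_\beta(n,\tau)\,(\cN_\beta(\tau))_k\dx\tau.
\]
This function agrees with $\Phi_\beta$ wherever $f$ vanishes. By the Cauchy--Schwarz inequality and Lem.~\ref{lem crude moments}, for $\beta\in\cG$,
\[
\|\Phi_\beta-\Phi_\beta^\circ\|^2\leq\frac{|U|}\delta\sum_{n\in\cB}f(n)\int_\R I_\beta(n,\tau)\,\cN_\beta(\tau)^{2k}\dx\tau=\frac{|U|}\delta\int_\R\cN_\beta^{2k+1}\dx\tau\leq\frac{X^r\ell^{o(1)}}K.
\]
Using Lem.~\ref{lem crude moments} again,
\[
\left|\sum_{n\in\cB}u\,\Phi^\circ_\beta\right|=\frac1\delta\left|\int_\R Z_\beta[u]\,(\cN_\beta)_k\dx\tau\right|\leq\frac{X^{1/2}\ell^{o(1)}}\delta\left(\int_\R Z_\beta[u]^2\dx\tau\right)^{1/2}.
\]
By Lem.~\ref{lem variance}, the mean of the last factor over $\beta\in\cE$ is $O((\delta/|\cE|)^{1/2}\|u\|)$. Since $\|u\|^2=\sum uF$ and $|\cE|\ll1$, we obtain
\[
\|u\|^2\leq\ell^{o(1)}\left(\left(\frac{X}{\delta|\cE|}\right)^{1/2}+\left(\frac{X^r}K\right)^{1/2}\right)\|u\|\leq\ell^{o(1)}\left(\frac{X^r}{K|\cE|}\right)^{1/2}\|u\|.
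\]
Thus $\|u\|^2\leq X^r\ell^{-\epsilon+o(1)}$, which contradicts Eq.~\eqref{eq lower} for large $X$.
\end{proof}

\begin{cor}
\label{cor scales}
For almost every $\beta\in\cC$, there is a set $\cJ\subset\N$ of density one with the following property. Let $k\geq0$, let $\Omega$ be a dyadic cube and let $U$ have rational endpoints. Then $\beta$ is good at scale $X=2^j$ for all large $j\in\cJ$, and the sum in Eq.~\eqref{eq key} is $o(X^r/K)$ as $j\to+\infty$ in $\cJ$. If $\kappa>1$, we can take $\cJ=\N$.
\end{cor}

\begin{proof}
Fix $(k,\Omega,U)$. Choose $\epsilon\in(0,\kappa)$, with $\epsilon<\kappa-1$ if $\kappa>1$. Let $\cE_j$ be the union of $\cC\setminus\cG$ and $\cE$ at scale $2^j$. By Lem.~\ref{lem good} and Prop.~\ref{prop key}, we have $|\cE_j|\ll j^{\epsilon-\kappa}$.

If $\kappa>1$, the Borel--Cantelli Lemma shows that almost every $\beta$ lies in only finitely many $\cE_j$. In all cases $\sum_j|\cE_j|/j<+\infty$, so that $\sum_j\one_{\cE_j}(\beta)/j$ converges for almost every $\beta$. The set $\{j\mid\beta\in\cE_j\}$ then has density zero, by Kronecker's Lemma.

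There are countably many triples $(k,\Omega,U)$. To conclude, recall that for any countable family of sets of density zero, there is one set of density zero containing all but finitely many elements of each.
\end{proof}

\subsection{Factorial moments}
\label{subsec moments}

In Sect.~\ref{subsec moments} and~\ref{subsec conclusion}, we fix $\beta$ and $\cJ$ as in Cor.~\ref{cor scales}, and we assume that the $\beta_i$ are linearly independent over $\Q$. Since $a$ is arbitrary, this covers almost every $\beta\in(0,+\infty)^r$. Limits in $X=2^j$ are taken along $j\in\cJ$. We set $\beta_*=\min_i\beta_i$ and, for a bounded function $\chi$,
\[
m_k(\chi)=\frac1X\int_\R\chi\left(\frac\tau X\right)(\cN_\beta(\tau))_k\dx\tau.
\]

\begin{prop}
\label{prop moments}
Let $U$ have rational endpoints, let $k\geq0$, and let $\chi$ be continuous with compact support in $(0,\beta_*)$. Then
\[
m_k(\chi)\xrightarrow[X\to+\infty]{}\int\chi(x)\,\big(|U|\,\mu(x)\big)^k\dx x.
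\]
\end{prop}

\begin{proof}
For $k\geq0$ and a function $h$ on $[0,1]^r$, we define two positive linear forms by
\[
\Lambda_k(h)=\frac K{X^r}\sum_{n\in\cB}h\left(\frac nX\right)f(n)\Phi_\beta(n),\qquad\overline\Lambda_k(h)=\frac K{X^r}\sum_{n\in\cB}h\left(\frac nX\right)\overline f(n)\Phi_\beta(n).
\]
By Cor.~\ref{cor scales}, we have $\Lambda_k(h)-\overline\Lambda_k(h)\to0$ when $h$ is the indicator function of a dyadic cube. Since $f$ takes its values in $\{0,1\}$, we have the two identities
\begin{align}
\sum_{n\in\cB}f(n)I_\beta(n,\tau)\big(\cN_\beta(\tau)-f(n)\big)_k&=(\cN_\beta(\tau))_{k+1},\label{eq id1}\\
\sum_{n\in\cB}I_\beta(n,\tau)\big(\cN_\beta(\tau)-f(n)\big)_k&=\big(Z_\beta[1](\tau)-k\big)(\cN_\beta(\tau))_k.\label{eq id2}
\end{align}

Let us first check that the total masses are bounded. Clearly $\overline\Lambda_0(1)=O(1)$. By Eq.~\eqref{eq id1}, we have $m_{k+1}(1)=\Lambda_k(1)=\overline\Lambda_k(1)+o(1)$. By Eq.~\eqref{eq f bar}, Eq.~\eqref{eq id2} and the bound $Z_\beta[1]\ll K$, we have $\overline\Lambda_k(1)\ll m_k(1)$ for $k\geq1$. By induction, $\Lambda_k(1)$ and $\overline\Lambda_k(1)$ are bounded for each $k$. Uniform approximation by step functions now shows that $\Lambda_k(h)-\overline\Lambda_k(h)\to0$ for every continuous $h$.

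We take $h(v)=\chi(\beta\cdot v)$. When $I_\beta(n,\tau)=1$, we have $h(n/X)=\chi(\tau/X)+o(1)$ uniformly. Hence $\Lambda_k(h)=m_{k+1}(\chi)+o(1)$ by Eq.~\eqref{eq id1}. Similarly, by Eq.~\eqref{eq f bar}, \eqref{eq id2} and~\eqref{eq candidates},
\[
\overline\Lambda_k(h)=\frac1X\int_\R\chi\left(\frac\tau X\right)\frac{c\,(Z_\beta[1](\tau)-k)}K\,(\cN_\beta(\tau))_k\dx\tau+o(1)=m_k(|U|\mu\chi)+o(1).
\]
Thus $m_{k+1}(\chi)=m_k(|U|\mu\chi)+o(1)$. Since $m_0(\chi)=\int\chi$, the result follows by induction on $k$.
\end{proof}

\subsection{Proof of Thm.~\ref{thm general}}
\label{subsec conclusion}

\paragraph{Restoring the discarded levels.} Let $\chi\geq0$ be as in Prop.~\ref{prop moments}, and let $\cN^*(\tau)$ be the number of $\lambda_j$ in $\tau+\delta U$. If $\tau/X$ lies in the support of $\chi$, these levels come from vectors $n\in\{0,\dots,X\}^r$. There are $O(K)$ of them by Lem.~\ref{lem counting}, and distinct vectors give distinct levels. By Eq.~\eqref{eq discarded}, only $O(X^r/z_0)$ vectors of $\prod_i(A_i\cap[0,X])$ satisfy $f(n)=0$. Replacing $\cN_\beta$ by $\cN^*$ therefore changes $m_k(\chi)$ by $O(K^k/z_0)=o(1)$. By the Bonferroni inequalities, Prop.~\ref{prop moments} also gives
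\[
\frac1X\int\chi\left(\frac\tau X\right)\one_{\{\cN^*(\tau)=0\}}\dx\tau\longrightarrow\int\chi(x)\,e^{-|U|\mu(x)}\dx x.
\]

\paragraph{Unfolding.} Let $V$ be a finite union of bounded intervals, and let $\cN'(\tau)$ be the number of $j$ such that $x_j-\cW(\tau)\in V$. Uniformly for bounded $v$ and for $x=\tau/X$ in the support of $\chi$, we have
\[
\cW(\tau+\delta v)-\cW(\tau)=\mu(x)v+o(1).
\]
When $x$ is restricted to a short interval, $\cN'$ thus lies between the counts $\cN^*$ attached to two sets $U^-\subset U^+$ with rational endpoints, for which $\mu(x)|U^\pm|$ is as close to $|V|$ as we wish. Using a partition of unity, we obtain
\begin{equation}
\label{eq unfolded}
\frac1X\int\chi\left(\frac\tau X\right)\one_{\{\cN'=0\}}\dx\tau\to e^{-|V|}\int\chi\qquad\text{and}\qquad\frac1X\int\chi\left(\frac\tau X\right)(\cN')_k\dx\tau\to|V|^k\int\chi.
\end{equation}

\paragraph{Convergence in distribution.} Given a large $E$, let $X=2^j$ be such that $\beta_*/4<E/X\leq\beta_*/2$. We exclude the energies $E$ for which $j\notin\cJ$. They form a set of logarithmic density zero, which is empty if $\kappa>1$.

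After extracting a subsequence, we may assume that $E/X$ converges to some $y$. Let $t$ be uniform in $[0,\cW(E)]$ and let $\tau=\cW^{-1}(t)$, so that $\Xi_E(V)=\cN'(\tau)$. The law of $\tau/X$ converges in total variation to the one with density $ry^{-r}x^{r-1}\one_{[0,y]}(x)$. This density is a limit in $L^1$ of admissible functions $\chi$. Hence $\P(\Xi_E(V)=0)\to e^{-|V|}$ by Eq.~\eqref{eq unfolded}.

Besides, (R1) implies that $\card\{j\mid\lambda_j\leq\lambda\}\sim\cW(\lambda)$, that is $x_j\sim j$. Hence $\E[\Xi_E(V)]\to|V|$. By Thm.~\ref{thm Kallenberg}, we conclude that $\Xi_E\to\Pi$ in distribution.

\paragraph{Moments and correlations.} Assume now that $\kappa>1$. Take $\chi\geq1$ on $[\beta_*/8,\beta_*/2]$ in Eq.~\eqref{eq unfolded}. For every $k$, this shows that the integral of $(\cN'(\cW^{-1}(t)))^k$ over $t\in[\cW(E/2),\cW(E)]$ is $O(\cW(E))$. Summing over the energies $2^{-m}E$, we see that all the moments of $\Xi_E(V)$ are bounded. They therefore converge to those of $\Pi(V)$.

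For the same reason, the factorial moment measures of $\Xi_E$ converge vaguely to those of $\Pi$, which are the Lebesgue measures. Let us test them against $\varphi(u_1)h(u_2-u_1,\dots,u_k-u_1)$, where $h\geq0$ and $\varphi$ is a continuous probability density supported in $[0,1]$. In this way, each tuple with $1\leq x_{j_1}\leq\cW(E)$ gets the weight $\cW(E)^{-1}$, and those with $x_{j_1}>\cW(E)+1$ get no weight. Since $x_j\sim j$, the convergence of the correlations follows by monotonicity.

\paragraph{Spacings.} Let $T=\cW(E)$. For $s>0$, we have
\[
\frac1T\sum_{x_j\leq T}\max(x_{j+1}-x_j-s,0)=\P\big(\Xi_E([0,s])=0\big)+o(1)\longrightarrow e^{-s}.
\]
The left-hand side is convex in $s$, so its right derivative converges to $-e^{-s}$. This is the first statement of Cor.~\ref{cor spacings}, the case $s=0$ being trivial. The proof of Thm.~\ref{thm general} is complete.\qed

\subsection{Failure of the full limit for two factors}
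\label{subsec two}

\begin{proof}[Proof of the second point of Thm.~\ref{thm two}]
Let $\gamma=\beta_2/\beta_1$. The series $\sum(q\ln q\ln\ln q)^{-1}$ diverges. By Khintchine's Theorem~\cite{Khi}, for almost every $\gamma$ there are infinitely many $q$ for which some integer $p$ satisfies $|q\gamma-p|\leq(q\ln q\ln\ln q)^{-1}$. For such a $q$, let $E=\frac{\beta_2}{10}\,q\ln q\ln\ln q$.

If $\lambda=\beta_1n_1+\beta_2n_2\leq E$, then
\[
\frac{q\lambda}{\beta_1}=qn_1+pn_2+n_2(q\gamma-p)
\]
lies within $\frac1{10}$ of an integer. Thus a proportion $\frac45+o(1)$ of $[E/2,E]$ is covered by intervals of length $4\beta_1/(5q)$ that contain no eigenvalue. On $[E/2,E]$ we have $\cW'\asymp E/\ln E\asymp q\ln\ln q$, so the unfolded lengths of these intervals tend to infinity. Since $\cW(E/2)\sim\frac14\cW(E)$, it follows that
\[
\liminf\P\big(\Xi_E([0,s])=0\big)\geq\frac35
\]
along this sequence, for every $s>0$. For $s=1$, this is incompatible with convergence to $\Pi$.
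\end{proof}

\appendix

\section{Reminder on some classical results}
\label{app reminder}

We state here three results in the form in which they are used above. The first one follows from Mahler's inequalities for the successive minima of polar bodies, and from the existence of a basis adapted to these minima; see~\cite[Chap.~V and~VIII]{Cas}.

\begin{thm}[Mahler]
\label{thm Mahler}
There is a constant $C_r$ with the following property. Let $D\subset\R^r$ be a symmetric convex body with polar body $D^*$, and let $R>0$. If $RD^*$ contains no non-zero integer vector, then $\Z^r$ has a basis contained in $C_rR^{-1}D$.
\end{thm}

The second one is a special case of the Fundamental Lemma of sieve theory; see~\cite[Lem.~6.3]{IK}.

\begin{thm}
\label{thm fundamental}
Let $m\geq1$ and $z\geq2$. For each prime $p\leq z$, choose $\omega(p)\leq\min(m,p/2)$ residue classes modulo $p$. If $s$ is large enough in terms of $m$, then the number of elements of an interval of integers $J$ that avoid all these classes is
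\[
\big(1+O_m(e^{-s})\big)\card(J)\prod_{p\leq z}\left(1-\frac{\omega(p)}p\right)+O_m\big(z^s(s\ln z)^m\big).
\]
\end{thm}

The last one is Kallenberg's criterion~\cite[Chap.~4]{Kal}, for a Poisson limit.

\begin{thm}[Kallenberg]
\label{thm Kallenberg}
Let $(\Xi_n)$ be point processes on $\R$. Assume that $\P(\Xi_n(V)=0)\to e^{-|V|}$ and $\E[\Xi_n(V)]\to|V|$ for every finite union $V$ of bounded intervals. Then $\Xi_n\to\Pi$ in distribution.
\end{thm}

\section{A technical lemma}
\label{app technical}

This appendix contains the proof of Lem.~\ref{lem decoupling}. Let $P$ be a prime and let $\F_P$ be the field with $P$ elements. We write $\E$ for a uniform average. The Gowers norm of $g:\F_P\to\R$ is defined by
\[
\|g\|_{U^s}^{2^s}=\E_{n\in\F_P,\,h\in\F_P^s}\prod_{\omega\in\{0,1\}^s}g(n+\omega\cdot h).
\]
Suppose that $G_0,\dots,G_m:\F_P^{m+1}\to[-1,1]$ are such that $G_t$ does not depend on the variable $a_t$. Applying the Cauchy--Schwarz inequality once for each variable, we have the standard bound
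\begin{equation}
\label{eq box}
\left|\E_{a_0,\dots,a_m}\,g(a_0+\dots+a_m)\prod_{t=0}^mG_t(a_0,\dots,a_m)\right|\leq\|g\|_{U^{m+1}}.
\end{equation}

\begin{proof}[Proof of Lem.~\ref{lem decoupling}]
The case $m=0$ follows from Lem.~\ref{lem sieve}, so we assume that $m\geq1$. Let $P$ be a prime between $X\ell^{C'+1}$ and $2X\ell^{C'+1}$. For large $X$, all the integers $n+j_t\cdot y$ under consideration lie in $(-P/2,P/2)$. We may therefore regard $f_i$ and $g=(\nu_i-1)\one_J$ as functions on $\F_P$. The quantity to be bounded is at most
\[
P^{M+1}\,\E_{y\in\F_P^M}\,\E_{n\in\F_P}\ \eta(y)\,g(n)\prod_{t=1}^mf_i(n+j_t\cdot y),
\]
for suitable signs $\eta(y)$.

The vectors $j_t$ are non-zero modulo $P$, and $P>m$. Hence there is $e\in\F_P^M$ such that $c_t=j_t\cdot e\neq0$ for all $t$. We replace $y$ by $y+xe$, average over $x\in\F_P$, and then fix $y$. If $(a_0,\dots,a_m)$ is uniform in $\F_P^{m+1}$, then the pair
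\[
n=a_0+\dots+a_m,\qquad x=-\sum_{t=1}^m\frac{a_t}{c_t}
\]
is uniform in $\F_P^2$. Moreover, $x$ does not depend on $a_0$, and $n+c_tx$ does not depend on $a_t$. By Eq.~\eqref{eq box}, our quantity is at most $P^{M+1}\|g\|_{U^{m+1}}$. Since $P=X\ell^{O(1)}$, it remains to prove that $\|g\|_{U^s}\ll\ell^{-C''}$ for all fixed $s$ and $C''$.

The function $g$ is supported in $[1,X]$ and $P/X\to+\infty$. Hence
\[
\|g\|_{U^s}^{2^s}=P^{-s-1}\sum_{h\in\Z^s\cap(-X,X)^s}\ \sum_{n\in J_h}\ \prod_{\omega\in\{0,1\}^s}\big(\nu_i(n+\omega\cdot h)-1\big),
\]
where $J_h=\bigcap_\omega(J-\omega\cdot h)$ is an interval. Suppose that the integers $\omega\cdot h$ are distinct. We expand the product and apply Lem.~\ref{lem sieve} to each term. The main terms cancel, so the sum over $n$ is $O(X\ell^{-C''})$ for every fixed $C''$. There are $O(X^{s-1})$ other vectors $h$, and each of them contributes $O(X\ell^{2^s})$. This concludes the proof.
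\end{proof}

\end{document}
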